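\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ggo}{\mathfrak g}
\newcommand{\ngo}{\mathfrak n}
\newcommand{\nca}{\mathcal N}
\newcommand{\mca}{\mathcal M}
\newcommand{\G}{\mathrm{GL}_n}
\newcommand{\Or}{\mathrm O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
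\newtheorem{example}[theorem]{Example}

\title{Manifolds of negative Ricci curvature: cusp and volume questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the thin part of a complete manifold with bounded sectional curvature and negative Ricci curvature. The stratification of the variety of nilpotent Lie brackets attaches an Einstein solvmanifold to every nilpotent Lie algebra. We prove that each nilpotent cusp of full rank in a nonpositively curved Einstein manifold is asymptotic to the solvmanifold attached to its fundamental group. As an application, in every dimension at least $5$ there is a finite volume manifold of pinched negative curvature with no complete Einstein metric of nonpositive curvature. We also settle the Ricci version of the Heintze--Margulis lemma. If $\sec\geq-1$ and $\Ric\leq-\lambda<0$, then the $\eps$-thin part occupies at most a fraction $C\eps^s$ of the volume, so the volume is bounded below in terms of $\lambda$ and the dimension. No such bound holds under the hypothesis $\Ric<0$ alone.
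\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A complete manifold of finite volume and bounded curvature has a thick part, where the injectivity radius is large, and a thin part, which is governed by nilpotent groups. Under pinched negative sectional curvature the thick part is never empty, and the ends are cusps over infranilmanifolds (see \cite{BGS}). We are interested in what the Ricci curvature says about this picture. The first question concerns the ends.

\begin{quote}
{\bf Problem 1}. What is the asymptotic geometry of a cusp of a negatively curved Einstein manifold?
\end{quote}

The asymptotic results known to us concern metrics which are assumed to be comparable to a real or complex hyperbolic cusp (see \cite{A,FHJ}). For general nilpotent groups, B\"ohm and Lafuente \cite{BL2} proved rigidity when the isometry group is cocompact, and Thompson \cite{T} studied Einstein metrics of cohomogeneity one. Without the Einstein condition, Belegradek and Kapovitch \cite{BK} bounded the pinching of a cusp in terms of its nilpotency step.

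A general cusp has no continuous symmetry. Its fundamental group determines a nilpotent Lie algebra $\ggo$, but Lauret and Will \cite{LW} showed that even a $2$-step algebra need not be the nilradical of an Einstein solvmanifold. Their method nevertheless provides a candidate for the limit. The bracket of $\ggo$ lies in one stratum of the variety of nilpotent Lie brackets, and inside that stratum it degenerates to the nilradical of an Einstein solvmanifold $S(\ggo)$. Our answer to Problem 1 is the following (Theorem \ref{cusp}).

\begin{quote}
Let $X^{n+1}$, $n\geq2$, be complete and simply connected, with $\sec\leq0$ and $\Ric=-g$. Suppose that a lattice of the $n$-dimensional simply connected nilpotent group with Lie algebra $\ggo$ is realized as a discrete group of isometries of $X$. Then the quotient has a cusp, and along it $X$ converges smoothly to $S(\ggo)$.
\end{quote}

This bears on an existence question.

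\begin{quote}
{\bf Problem 2}. Does every finite volume manifold of pinched negative curvature admit a negatively curved Einstein metric?
\end{quote}

We refer to \cite{FO,FP} for the closed case, which we do not address. Combining Theorem \ref{cusp} with Ontaneda's hyperbolization \cite{O}, we obtain noncompact counterexamples in every dimension at least $5$. They admit no complete Einstein metric of nonpositive curvature, of finite volume or not (Theorem \ref{non}).

The last question concerns the thick part. By the Heintze--Margulis lemma, a complete $n$-manifold with $-1\leq\sec<0$ has volume at least $v(n)>0$. The Kazhdan--Margulis theorem \cite{KM} gives a similar bound for locally symmetric spaces of noncompact type. The condition shared by these two classes is negative Ricci curvature, which leads to a question usually attributed to Gromov.

\begin{quote}
{\bf Problem 3}. Can a closed $n$-manifold with $\sec\geq-1$ and negative Ricci curvature have arbitrarily small volume?
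\end{quote}

Rong \cite{R} excluded this when $\Ric\leq-\lambda<0$ and the diameter is bounded. Cheeger and Tian \cite{CT} proved a noncollapsing theorem for Einstein $4$-manifolds. We remove the diameter bound in all dimensions, and show that the thick part carries almost all of the volume (Theorem \ref{thin}).

\begin{quote}
If $M^n$ is complete, of finite volume, $\sec\geq-1$ and $\Ric\leq-\lambda<0$, then the set where the injectivity radius is less than $\eps$ has volume at most $C\eps^s\vol M$. Here $C,s>0$ depend only on $n$ and $\lambda$.
\end{quote}

For locally symmetric spaces this estimate is due to Gelander, Levit and Margulis \cite{GLM}. The uniform bound on $\Ric$ is necessary: under $\Ric<0$ alone, collapse occurs in every dimension $n\geq3$ (Proposition \ref{sharp}). Thus both readings of Problem 3 are settled.

Our approach, taken from \cite{LW}, is to let the Lie bracket vary and to follow its degenerations. Section \ref{pre} recalls what we need about the moment map. In Section \ref{lim} we show that all limits of a cusp are Einstein solvmanifolds, using that there are only finitely many strata. In Section \ref{st} we prove that the limit brackets are degenerations of $\ggo$ which do not leave its stratum. Section \ref{app} contains the examples. In Section \ref{volume} we look at the thin part at the scale of its shortest loop. At that scale the bracket degenerates to zero, so the stratification itself is not needed. We combine a Bochner formula for commuting Killing fields, in the spirit of \cite{R}, with the height functions on lattices of Eskin, Margulis and Mozes \cite{EMM}.

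\section{Preliminaries on the moment map}\label{pre}

Let $\nca\subset\Lambda^2(\RR^n)^*\otimes\RR^n$ be the set of nilpotent Lie brackets. The group $\G$ acts by $A.\mu=A\mu(A^{-1}\cdot,A^{-1}\cdot)$, and $\pi$ denotes the derivative of this action. We put $\|\mu\|^2=\sum_{i,j}|\mu(e_i,e_j)|^2$ and use the trace inner product on matrices. Let $\R_\mu$ be the Ricci operator of the nilmanifold defined by $\mu$ and the canonical inner product. For symmetric $S$, the operator $\pi(S)$ is symmetric and
\begin{equation}\label{mm}
\la\R_\mu,S\ra=\tfrac14\la\pi(S)\mu,\mu\ra,\qquad \tr\R_\mu=-\tfrac14\|\mu\|^2.
\end{equation}
Thus $m(\mu)=4\R_\mu/\|\mu\|^2$ is the moment map. Set $F=\|m\|^2$.

\begin{theorem}\label{git}
Let $\mu\in\nca$, $\mu\neq0$.
\begin{itemize}
\item[(i)] \cite{H,L} The bracket $\mu$ is a critical point of $F$ if and only if $\R_\mu=cI+D$ with $c\in\RR$ and $D\in\Der(\mu)$. In that case $D$ is positive definite, and the extension $S_\mu$ of the nilmanifold by $D/\sqrt{\tr D}$ is Einstein with constant $c$.
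\item[(ii)] \cite[Section 3]{LW} The set $\nca\smallsetminus\{0\}$ is a finite union of $\G$-invariant strata $\mathcal S_\beta$, labelled by diagonal matrices. On $\mathcal S_\beta$ one has $F\geq\|\beta\|^2$, with equality exactly at the critical points, where $m$ is conjugate to $\beta$.
\item[(iii)] \cite{N,HSS,BL1} The minima of $F$ on $\overline{\G.\mu}\smallsetminus\{0\}$ lie in the stratum of $\mu$, and up to scaling they form a single $\Or(n)$-orbit.
\end{itemize}
\end{theorem}

\begin{definition}
Let $\ggo=(\RR^n,\mu)$ be nilpotent. If $\mu\neq0$, then $S(\ggo)$ is the solvmanifold $S_\nu$ of a minimum $\nu$ as in (iii). If $\mu=0$, then $S(\ggo)$ is real hyperbolic $(n+1)$-space. In both cases the Einstein constant is normalized to $-1$.
\end{definition}

For symmetric $S$, the function $\|e^{tS}.\mu\|^2$ is a positive combination of exponentials in $t$, so its logarithm is convex. By \eqref{mm},
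\begin{equation}\label{convex}
\log\|e^S.\mu\|\geq\log\|\mu\|+\la m(\mu),S\ra\geq\log\|\mu\|-\sqrt{F(\mu)}\,\|S\|.
\end{equation}

\section{The limits of a cusp}\label{lim}

In this section and the next, $X$ is a complete simply connected manifold of dimension $n+1\geq3$ with $\sec\leq0$ and $\Ric=-g$. It follows that $\sec\geq-1$, and by elliptic regularity all covariant derivatives of the curvature are bounded. We fix a discrete group $\Gamma$ of isometries of $X$ which is isomorphic to a lattice in a simply connected nilpotent Lie group of dimension $n$, with Lie algebra $\ggo$. Standard facts on nonpositive curvature are taken from \cite{BGS,BH}.

\begin{lemma}\label{horo}
There is a unit speed geodesic $c$ such that $\Gamma$ preserves each horosphere $H_t\ni c(t)$ centered at $c(\infty)$. For any such $c$, the quotients $\Gamma\backslash H_t$ are compact.
\end{lemma}

\begin{proof}
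The centralizer of a parabolic isometry preserves the horospheres centered at some point at infinity. So for the first claim it suffices to find a central parabolic element. There are no elliptic elements other than $1$.

If $\Gamma$ is not abelian, take a central element $z\neq1$ of $[\Gamma,\Gamma]$. Were $z$ hyperbolic, translation along its axes would define a homomorphism $\Gamma\to\RR$ not vanishing on $z$, which is absurd. If $\Gamma$ is abelian and has no parabolic element, the flat torus theorem gives a flat totally geodesic hypersurface. The Gauss equation then reads $-(n+1)=-2$, whereas $n\geq2$.

Finally, $H_t$ is contractible. Hence the $n$-manifold $\Gamma\backslash H_t$ is homotopy equivalent to a closed $n$-dimensional nilmanifold, and so it is compact.
\end{proof}

We fix such a geodesic and a parallel orthonormal frame of its normal bundle. Every sequence $t_i\to\infty$ has a subsequence along which $X$, with this frame at $c(t_i)$, converges smoothly to a manifold $X_\infty$, and $\Gamma$ converges to a closed group $G$ of isometries of $X_\infty$. We call such a subsequence {\it convergent}, and $(X_\infty,G)$ a {\it limit of the cusp}.

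The geodesics $c(t_i+\cdot)$ converge to a geodesic $c_\infty$. The Busemann functions converge as well, because by Euclidean comparison the limit defining them is uniform on balls of fixed radius around $c(t_i)$. Thus $G$ is a nilpotent Lie group which preserves the horospheres $H_t^\infty\ni c_\infty(t)$.

\begin{lemma}\label{trans}
The group $G$ acts simply transitively on each $H^\infty_t$. In particular, it is connected, simply connected and of dimension $n$.
\end{lemma}

\begin{proof}
The flow along the rays asymptotic to $c$ is $\Gamma$-equivariant and does not increase distances. Hence the distances induced from $\Gamma\backslash X$ on $\Gamma\backslash H_t$, pulled back to $\Gamma\backslash H_0$, decrease uniformly to a pseudodistance. It follows that all the spaces $G\backslash H_t^\infty$ are isometric to one compact space. A surjective $1$-Lipschitz map between isometric compact spaces is an isometry, so the flow in $X_\infty$ induces isometries between them.

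The nilpotent group $G$ is compactly generated, since it acts properly and cocompactly on $H_0^\infty$. It therefore has a compact normal subgroup $K$ containing all its compact subgroups. The fixed set of $K$ is a nonempty, complete, totally geodesic submanifold, invariant under $G$ and under the flow. So a whole horoball lies within bounded distance of it. As a horoball contains arbitrarily large balls, the fixed set is $X_\infty$. Thus $G$ acts freely. By the previous paragraph, we obtain a Riemannian submersion from $X_\infty$ onto a Riemannian product $G\backslash X_\infty=\RR\times B$, with $B$ closed and connected.

Suppose that $\dim B>0$, and let $\sigma$ be a horizontal lift of a geodesic of some $\{t\}\times B$. We view the Lie algebra $\ngo$ of $G$ as an algebra of Killing fields, and claim that they are all parallel along $\sigma$. Choose a filtration $0=\ngo_0\subset\dots\subset\ngo_r=\ngo$ with $(\Ad(a)-I)\ngo_{j+1}\subset\ngo_j$ for all $a\in G$. Assume the claim for $\ngo_j$ and take $W\in\ngo_{j+1}$. Let $W^\perp$ be the component of $W$ orthogonal to the values of $\ngo_j$. Its norm is $G$-invariant, hence bounded along $\sigma\subset H_t^\infty$. Since $\ngo_j$ consists of parallel Jacobi fields along $\sigma$, the field $W^\perp$ is a Jacobi field too. Being bounded, it is parallel. Moreover, for $Z\in\ngo_j$,
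$$
\la\nabla_{\sigma'}W,Z\ra=\la\nabla_{\sigma'}W,Z\ra-\la W,\nabla_{\sigma'}Z\ra=\la[W,Z],\sigma'\ra=0.
$$
This proves the claim.

Consequently $\nabla_YW=0$ and $\Rm(W,Y)Y=0$ for all $W\in\ngo$ and all horizontal $Y$ tangent to a horosphere. In particular O'Neill's integrability tensor vanishes, and $B$ has nonpositive curvature and Ricci curvature $-1$. But $\pi_1(B)=\pi_0(G)$ is nilpotent, and a closed nonpositively curved manifold with solvable fundamental group is flat. This contradiction shows that $B$ is a point.
\end{proof}

Let $L(t)$ be the symmetric matrix such that $J'=-LJ$ for the normal Jacobi fields along $c$ which are bounded on $[0,\infty)$. Put $h=\tr L$. We have $0\leq L\leq I$ and $L'=L^2+\Rm(\cdot,c')c'$. Such Jacobi fields are determined by their initial values. So along a convergent sequence, $L(t_i+\cdot)$ converges locally in $C^1$ to the corresponding matrix of $c_\infty$.

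By Lemma \ref{trans}, the metric of a limit is $dt^2+g_t$, with $g_t$ left invariant on $G$. Evaluation at $c_\infty(t)$ gives an isomorphism $E_t:\ngo\to\RR^n$ with $E_t'=-LE_t$. It carries the bracket of $\ngo$ to some $\mu(t)\in\nca$. The Einstein equations give
\begin{equation}\label{ode}
\mu'=-\pi(L)\mu,\qquad L'=hL-I-\R_\mu,\qquad h'=\|L\|^2-1.
\end{equation}
The next lemma is a one-dimensional relative of the Bochner arguments in \cite{BL2}.

\begin{lemma}\label{mono}
In any limit of the cusp, $h'\leq0$. If $h'$ vanishes somewhere, then $L$ and $\mu$ are constant.
\end{lemma}

\begin{proof}
Put $Q=h'=\|L\|^2-1$. By \eqref{mm} and \eqref{ode},
$$
\la(\R_\mu)',L\ra=-\tfrac12\|\pi(L)\mu\|^2,\qquad L''=QL+hL'-(\R_\mu)'.
$$
Therefore
\begin{equation}\label{Q}
Q''-hQ'-2(1+Q)Q=2\|L'\|^2+\|\pi(L)\mu\|^2.
\end{equation}
Both $Q$ and $h$ are bounded on $\RR$. Evaluate \eqref{Q} along a sequence with $Q\to\sup Q$, $Q'\to0$ and $\limsup Q''\leq0$. This gives $\sup Q\leq0$. A zero of $Q$ is thus a maximum, and \eqref{Q} shows that $L'=0$ and $\mu'=0$ there. By uniqueness for \eqref{ode}, the solution is constant.
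\end{proof}

For a constant solution we have $\|L\|=1$, $L\in\Der(\mu)$ and $\R_\mu=-I+hL$. Hence $L$ is positive definite, and $X_\infty$ is $S_\mu$, or real hyperbolic space if $\mu=0$. We take the trace and use that $\la\R_\mu,L\ra=0$ by \eqref{mm}. This yields
\begin{equation}\label{values}
\|\R_\mu\|^2=\tfrac14\|\mu\|^2=n-h^2,\qquad\text{and}\qquad F(\mu)=\frac1{n-h^2}\quad\text{if }\mu\neq0.
\end{equation}

\begin{proposition}\label{solv}
On $X$, the function $h(t)$ has a limit as $t\to\infty$. In every limit of the cusp, $L$ and $\mu$ are constant.
\end{proposition}

\begin{proof}
By \eqref{values} and Theorem \ref{git}, (ii), only finitely many values of $h$ occur for constant solutions. If $\liminf h<\limsup h$, choose a number $h_0$ strictly between them which is not one of these values. There are times $t_i\to\infty$ with $h(t_i)=h_0$ and $h'(t_i)\geq0$. A limit along them contradicts Lemma \ref{mono}. So $h(t)$ converges. In every limit $h$ is then constant, and Lemma \ref{mono} applies again.
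\end{proof}

\section{The stratum of a cusp}\label{st}

We now identify the limits. From here on, $h>0$ denotes the limit value in Proposition \ref{solv}. We replace $\Gamma$ by a subgroup of finite index such that $\Lambda=\log\Gamma\subset\ggo$ is closed under sums and brackets. There are an integer $k\geq1$ and group words $w_1,w_2$ such that
\begin{equation}\label{words}
\exp k(Y+Z)=w_1(\exp Y,\exp Z),\qquad \exp k[Y,Z]=w_2(\exp Y,\exp Z)
\end{equation}
in every simply connected nilpotent Lie group of step at most $n$. See \cite[Chapter 6]{Se} for both facts.

For $Y\in\Lambda$ let $D_t(Y)=d(c(t),\exp(Y)c(t))$. As a function of $t$ this is convex, nonincreasing and $2$-Lipschitz. Given a convergent sequence $t_i$, we identify $\ngo$ with $(\RR^n,\mu)$ by $E_0$. For $Y_i\in\Lambda$ and $y\in\ngo$, we write $Y_i\leadsto y$ if the isometries $\exp Y_i$ converge to $\exp y$. Every $y$ arises in this way. If $D_{t_i}(Y_i)$ is bounded, then a subsequence of $Y_i$ has such a limit.

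\begin{lemma}\label{hom}
If $Y_i\leadsto y$ and $Z_i\leadsto z$, then $Y_i+Z_i\leadsto y+z$ and $[Y_i,Z_i]\leadsto\mu(y,z)$.
\end{lemma}

\begin{proof}
In any limit $L$ is constant and positive definite. So an element of $G$ whose displacement is constant along $c_\infty$ is trivial. It follows that $D_t(W)\to0$ for each fixed $W\in\Lambda$.

We claim that $D_{t_i}(W_i)$ is bounded whenever $D_{t_i}(kW_i)$ is. Otherwise, along a subsequence, there are $s_i\to\infty$ with $D_{t_i+s_i}(W_i)=1$. The convex functions $s\mapsto D_{t_i+s_i+s}(kW_i)$ are uniformly bounded on $[-s_i,\infty)$, so they subconverge to a constant. A limit along $t_i+s_i$ then contains an element $a\neq1$ with $a^k=1$, contrary to Lemma \ref{trans}.

The lemma now follows from \eqref{words} and the uniqueness of $k$-th roots in $G$.
\end{proof}

Let $\mu_\ggo$ denote the bracket of $\ggo$.

\begin{lemma}\label{linear}
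For large $i$ there are linear isomorphisms $A_i:\ggo\to\RR^n$ such that $A_iZ_i\to z$ whenever $Z_i\leadsto z$, also along subsequences. In particular $A_i.\mu_\ggo\to\mu$, so $\mu_\ggo$ degenerates to $\mu$.
\end{lemma}

\begin{proof}
Choose $Y_i^a\leadsto e_a$ for $a=1,\dots,n$. Let $\rho$ be any number such that $\exp y$ moves $c_\infty(0)$ by less than $\rho$ for all $y\in[0,1]^n$. Consider the finite set $\Omega_i=\{Z\in\Lambda:D_{t_i}(Z)\leq\rho\}$. There is $C=C(\rho)$ such that, for large $i$, every $Z\in\Omega_i$ satisfies
$$
2Z=Z'+\sum_a m_aY_i^a,\qquad Z'\in\Omega_i,\quad m_a\in\ZZ,\quad |m_a|\leq C.
$$
Indeed, a sequence of counterexamples would subconverge to some $z$ in a fixed compact set. By Lemma \ref{hom}, the integer parts $m_a$ of the coordinates of $2z$ would then work for large $i$. Iterating this identity and using that $\Omega_i$ is finite, we get
\begin{equation}\label{box}
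\Omega_i\subset\Big\{\sum_a x_aY_i^a:\ |x_a|\leq C\Big\}.
\end{equation}

For large $\rho$ and $i$, the set $\Omega_i$ contains all the $[Y_i^a,Y_i^b]$. Also $\exp\Omega_i$ generates $\Gamma$, because $H_t$ is connected and the diameter of $\Gamma\backslash H_t$ tends to zero. So the span of the $Y_i^a$ is a subalgebra containing $\Lambda$. As $\dim\ggo=n$, they form a basis of $\ggo$, and we define $A_iY_i^a=e_a$.

Let $Z_i\leadsto z$ and let $j$ be a positive integer. For large $i$ we have $jZ_i-\sum_a\lfloor jz_a\rfloor Y_i^a\in\Omega_i$. By \eqref{box}, $\limsup|A_iZ_i-z|\leq\sqrt n(C+1)/j$. Thus $A_iZ_i\to z$. Applied to $[Y_i^a,Y_i^b]$, this gives the last assertion.
\end{proof}

A degeneration may well fall into a higher stratum. What prevents this here is the speed at which the cusp shrinks.

\begin{theorem}\label{cusp}
As $t\to\infty$, the pointed manifolds $(X,c(t))$ converge smoothly to $S(\ggo)$. In particular, $S(\ggo)$ has nonpositive curvature. If $0\neq\mu_\ggo\in\mathcal S_\beta$, then $h^2=n-\|\beta\|^{-2}$, and the eigenvalues of $hL(t)$ converge to those of $I+\beta/\|\beta\|^2$.
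\end{theorem}

\begin{proof}
It suffices to show that every limit is $S(\ggo)$. If $\mu_\ggo=0$, this follows from Lemma \ref{linear}. Assume then that $\mu_\ggo\neq0$.

Every Euclidean norm on $\ggo$ has the form $q=|A\cdot|$ for an isomorphism $A:\ggo\to\RR^n$. Put $\Phi(q)=\log\|A.\mu_\ggo\|$. These norms form a symmetric space, whose distance is given by $d(|A\cdot|,|e^SA\cdot|)=\|S\|$ for symmetric $S$. The function $\Phi$ is Lipschitz, since $F$ is bounded.

Let $q_t$ be the norm whose unit ball is the ellipsoid of least volume containing the symmetric set $\{Y\in\Lambda:D_t(Y)\leq1\}$. We claim that $q_t$ is defined for large $t$, and that there is a constant $C_1=C_1(n)$ with the following property. For every convergent sequence and every fixed $s\geq0$,
\begin{equation}\label{ell}
d\big(q_{t_i+s},|e^{-sL}A_i\cdot|\big)\leq C_1\qquad\text{for large }i.
\end{equation}
To see this, note that $E_s=e^{-sL}$ is an automorphism of $\ngo$. If $|e^{-sL}y|<1$, then $\exp y$ moves $c_\infty(s)$ by less than $1$. Conversely, suppose that it moves $c_\infty(s)$ by at most $1$. Since $0\leq L\leq I$, the two points are at distance at most $e$ inside $H_s^\infty$. Since $\mu$ is nilpotent and $\|\mu\|^2\leq4n$, this bounds $|e^{-sL}y|$ in terms of $n$. By Lemma \ref{linear}, the convex hull of $e^{-sL}A_i\{D_{t_i+s}\leq1\}$ therefore lies, for large $i$, between two balls whose radii depend only on $n$. John's theorem now gives \eqref{ell}.

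Set $\tilde q_t=e^{t/h}q_t$. By \eqref{values}, in every limit
$$
\|L-I/h\|=\|\R_\mu\|/h=\sqrt{n-h^2}/h.
$$
Also $\|A_i.\mu_\ggo\|\to\|\mu\|\leq2\sqrt n$. Every sequence of times tending to infinity has a convergent subsequence. So \eqref{ell} implies that, for fixed $s$ and all large $t$,
$$
d(\tilde q_t,\tilde q_{t+s})\leq\frac sh\sqrt{n-h^2}+2C_1,\qquad \Phi(\tilde q_t)=\Phi(q_t)-\frac th\leq C_2-\frac th,
$$
for some constant $C_2$.

Let $\nu=A.\mu_\ggo$ be any point of the orbit. By \eqref{convex},
$$
\Phi(\tilde q_t)\geq\log\|\nu\|-\sqrt{F(\nu)}\;d(|A\cdot|,\tilde q_t).
$$
We take $t=js$, divide by $t$, and let first $j\to\infty$ and then $s\to\infty$. The result is
$$
(n-h^2)F(\nu)\geq1.
$$
In particular $h^2<n$. By \eqref{values}, every limit bracket $\mu$ is nonzero and satisfies $F(\mu)\leq F(\nu)$ for all $\nu$ in the orbit of $\mu_\ggo$. By Lemma \ref{linear}, it lies in the closure of that orbit. Theorem \ref{git}, (iii) gives $X_\infty=S(\ggo)$. The remaining assertions follow from Theorem \ref{git}, (ii) and \eqref{values}.
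\end{proof}

\section{Applications to negatively curved manifolds}\label{app}

Let $M^{n+1}$ be complete, of finite volume and pinched negative curvature. The fundamental group of a cusp of $M$ injects into $\pi_1(M)$, and it is virtually a lattice in an $n$-dimensional simply connected nilpotent group. We call the Lie algebra of this group the {\it algebra of the cusp}.

\begin{corollary}
If $\Ric=-g$, then along a cusp with algebra $\ggo$ the universal cover of $M$ converges to $S(\ggo)$. In dimension $4$, every cusp is asymptotically real hyperbolic or complex hyperbolic.
\end{corollary}

To obtain obstructions we need to find positive curvature in $S(\ggo)$. Suppose that $D=I+\R_\mu$ is a derivation of $\mu$, diagonal with entries $d_i$, and that $e_l$ is central. The shape operator of the nilradical in $S_\mu$ is $D/\sqrt{\tr D}$. So for $i\neq l$ the Gauss equation gives
\begin{equation}\label{sec}
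\sec(e_i,e_l)=\tfrac14\sum_j\la\mu(e_i,e_j),e_l\ra^2-\frac{d_id_l}{\tr D}.
\end{equation}

\begin{example}\label{fil}
For $n\geq4$, let $\mathfrak l_n$ be the algebra with brackets $[e_1,e_i]=e_{i+1}$, $2\leq i<n$. It is isomorphic to
$$
\mu(e_1,e_i)=\sqrt{\kappa(i-1)(n-i)}\;e_{i+1},\qquad \kappa^{-1}=1+\tfrac1{12}n(n-1)(n-2).
$$
Here $D$ is diagonal, with $d_1=\kappa$ and $d_i=1+\frac\kappa2(2i-n-2)$ for $i\geq2$. It is a derivation, so $S(\mathfrak l_n)=S_\mu$. Since $\tr D>d_1+d_{n-1}+d_n=2d_n$, formula \eqref{sec} gives
$$
\sec(e_1,e_n)>\tfrac\kappa4(n-2)-\tfrac\kappa2\geq0.
$$
\end{example}

\begin{example}
Let $\ggo$ be the $11$-dimensional $2$-step algebra of \cite[Example 3.7]{LW}, which is not an Einstein nilradical. The degeneration inside its stratum is computed there. It has $d_1=\frac12$, $d_8=\frac54$ and $\tr D=10$, and the only bracket with a component along $e_8$ is $\mu(e_1,e_3)=e_8/\sqrt2$. Hence $\sec(e_1,e_8)=\frac1{16}$ in $S(\ggo)$. So $\ggo$ is not the algebra of a cusp of any Einstein manifold of pinched negative curvature.
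\end{example}

\begin{theorem}\label{non}
In every dimension at least $5$ there is a complete manifold $M$ of finite volume and pinched negative curvature which admits no complete Einstein metric of nonpositive curvature. Neither does any manifold with the same dimension and fundamental group.
\end{theorem}

\begin{proof}
The algebra $\mathfrak l_n$ is rational, so it is the algebra of a closed nilmanifold $Q^n$. Being parallelizable, $Q$ bounds a compact manifold. Ontaneda \cite{O} proved that an almost flat manifold which bounds is the cusp cross-section of a complete finite volume manifold $M^{n+1}$ of pinched negative curvature. Thus $\pi_1(Q)\subset\pi_1(M)$.

Consider a complete nonpositively curved Einstein $(n+1)$-manifold with fundamental group $\pi_1(M)$. It is not flat, since $\pi_1(Q)$ is not virtually abelian. So it can be scaled to have $\Ric=-g$. By Theorem \ref{cusp}, $S(\mathfrak l_n)$ has nonpositive curvature, which contradicts Example \ref{fil}.
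\end{proof}

\section{The volume of the thin part}\label{volume}

In this section $n\geq2$ is the dimension of the manifold, and no sign is imposed on the sectional curvature.

\begin{theorem}\label{thin}
Given $n$ and $\lambda>0$, there are $C,s>0$ such that every complete $n$-manifold $M$ of finite volume with $\sec\geq-1$ and $\Ric\leq-\lambda$ satisfies
$$
\vol\{x\in M:\vol B(x,1)<\eps\}\leq C\eps^s\vol M\qquad\text{for all }\eps>0.
$$
In particular $\vol M\geq v(n,\lambda)>0$.
\end{theorem}

The hypotheses give $|\sec|\leq n$. By \cite{CGT}, the injectivity radius at $x$ is at least $c(n)\vol B(x,1)$. So the theorem implies the statement in Section \ref{intro}.

We begin by smoothing the metric. By \cite{Sh}, the Ricci flow exists for a time depending only on $n$, with $|\nabla^j\Rm|\leq C(n,j)t^{-j/2}$. The reaction term in the evolution equation of $\Ric$ is bounded, so the maximum principle gives $\Ric\leq-\lambda+C(n)t$. We stop at a small time and rescale. This is a bi-Lipschitz change of the metric with controlled constants, which affects the theorem only through $C$. After decreasing $\lambda$, we may therefore assume that
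\begin{equation}\label{reg}
|\sec|\leq10^{-4},\qquad |\nabla^j\Rm|\leq C_j\quad(j\geq1),\qquad \Ric\leq-\lambda.
\end{equation}
All constants in the proof depend only on $n$ and on these bounds.

\begin{lemma}\label{bochner}
There are $\eta\in(0,1)$ and $C$ with the following property. Let $X_1,\dots,X_k$ be commuting Killing fields, linearly independent over $\RR$, on a connected manifold satisfying \eqref{reg}. Put
$$
P_{ab}=\la X_a,X_b\ra+\eta\la\nabla X_a,\nabla X_b\ra,\qquad f=\tfrac1{2k}\log\det P.
$$
Then $\Delta f\geq\lambda/2$, and $|\nabla^jf|\leq C$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
A Killing field is determined by its $1$-jet at a point. So $P$ is positive definite and $k\leq n^2$. Write $P=U+\eta V$ and $T_a=\nabla X_a$. A change of basis adds a constant to $f$. At a given point we may thus assume that $P=I$ and that $U$ is diagonal, with entries $u_a=1-\eta|T_a|^2\in[0,1]$. Since $\nabla T_a=\Rm*X_a$, the bounds on $\nabla^jf$ follow once $\eta$ is fixed.

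As the fields commute, $T_aX_b=T_bX_a$. Hence $\nabla U_{ab}=-2T_aX_b$. Moreover $\la T_aX_b,X_c\ra$ is symmetric in $a,b$ and skew in $b,c$, so it vanishes. The skew-symmetric map $T_a$ thus sends the span of the $X_b$ to its orthogonal complement, which gives
$$
|T_a|^2\geq2\sum_{u_b>0}|T_aX_b|^2/u_b.
$$
We multiply by $u_a$, sum over $a$, and use $u_a/u_b+u_b/u_a\geq2$. Since $T_aX_b=0$ when $u_au_b=0$, we get
$$
|\nabla U|^2=4\sum_{a,b}|T_aX_b|^2\leq2\sum_au_a|T_a|^2.
$$
Bochner's formula reads $\tr\Delta U=2\sum_a(|T_a|^2-\Ric(X_a,X_a))$. With $\tau=\sum_a|T_a|^2$, it follows that
$$
\tr\Delta U-|\nabla U|^2\geq2\eta\sum_a|T_a|^4+2\lambda\sum_au_a\geq\tfrac2k\eta\tau^2+2\lambda(k-\eta\tau).
$$
We also have $|\nabla U|+|\nabla V|\leq C'\sqrt\tau$ and $|\Delta V|\leq C'(1+\tau)$, with $C'$ independent of $\eta$. Therefore
$$
2k\Delta f=\tr\Delta P-|\nabla P|^2\geq2\lambda k+\eta\big(\t\tfrac2k\tau^2-C''(1+\tau)\big).
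$$
The expression in parentheses is bounded below, so it suffices to take $\eta$ small.
\end{proof}

We now describe the short loops of $M$. Let $\mathcal E_x=T_xM\oplus\mathrm{End}(T_xM)$, with the norm $|(v,T)|^2=|v|^2+\eta|T|^2$, and put $p=n+n^2$. Let $\Xi(x)\subset\mathcal E_x$ be the finite set of pairs $(v,\mathrm{hol}_v^{-1}-I)$, where $|v|\leq1$, $\exp_xv=x$, and $\mathrm{hol}_v$ is the holonomy of this loop. Let $\ell(x)$ be the minimum of $\frac12$ and the norms of the nonzero elements of $\Xi(x)$.

We use the standard description of these loops by local isometries (see \cite{BuK}). Give the balls $B_r\subset T_xM$, $r\leq10$, the metric pulled back by $\exp_x$. Each $v$ as above equals $\gamma(0)$ for a unique isometric embedding $\gamma:B_5\to B_{10}$ with $\exp_x\circ\gamma=\exp_x$. The set $\Gamma_x$ of these maps is closed under inverses, and under those products which move $0$ by at most $1$. For $|z|\leq\frac14$ put
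$$
\xi_\gamma(z)=\big(\exp_z^{-1}\gamma(z),\ \Pi\circ d\gamma_z-I\big),
$$
where $\Pi$ is parallel transport from $\gamma(z)$ to $z$. Under $d\exp_x$, the $\xi_\gamma(z)$ of norm at most $\frac12$ are exactly the elements of $\Xi(\exp_xz)$ of norm at most $\frac12$.

By \eqref{reg}, the metric has bounded derivatives of all orders in the linear coordinates of $T_xM$. The second derivatives of an isometry are smooth functions of its $1$-jet, so Gronwall's lemma gives
\begin{equation}\label{jet}
C^{-1}|\xi_\gamma(z)|\leq\|\gamma-\id\|_{C^j(B_3)}\leq C(j)\,|\xi_\gamma(z)|\qquad(j\geq1,\ |z|\leq\tfrac14).
\end{equation}
In particular, the values of $\ell$ at points at distance at most $\frac14$ are comparable.

\begin{lemma}\label{lattice}
Let $(M_i,x_i)$ be complete manifolds satisfying \eqref{reg}, with $\ell_i=\ell(x_i)\to0$. Along a subsequence, the pulled back metrics converge smoothly, and there is a nonzero discrete additive group $\Lambda$ of commuting Killing fields on the limit ball $B_2$ such that
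$$
\ell_i^{-1}\,\Xi(\exp_{x_i}z)\longrightarrow\Lambda(z):=\{(Y(z),\nabla Y(z)):Y\in\Lambda\}
$$
in the pointed Hausdorff sense, for every $|z|\leq\frac14$.
\end{lemma}

\begin{proof}
Let $\gamma_i\in\Gamma_{x_i}$ satisfy $|\xi_{\gamma_i}(0)|=O(\ell_i)$. By \eqref{jet}, the maps $(\gamma_i-\id)/\ell_i$ subconverge smoothly to a vector field $Y$. It is a Killing field, and $\xi_{\gamma_i}(z)/\ell_i\to(Y(z),\nabla Y(z))$. Pass to a subsequence along which the sets $\ell_i^{-1}\Xi(x_i)$ converge, and let $\Lambda$ consist of the fields so obtained. Convergence at every $z$ then follows from \eqref{jet}.

Products and inverses of isometries give sums and negatives of fields, so $\Lambda$ is a group. Its shortest nonzero element at $0$ has norm $1$. If $\gamma_i$ and $\delta_i$ give $Y$ and $Z$, then their commutator differs from the identity by $O(\ell_i^2)$ in $C^1$. By the definition of $\ell_i$, it is the identity for large $i$. Since $(\delta_i\gamma_i-\gamma_i\delta_i)/\ell_i^2\to[Y,Z]$, the fields commute.
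\end{proof}

By Hermite's reduction theorem, there is $\theta\in(0,1)$ such that every Euclidean lattice of rank $k\leq p$ has a basis with $|\xi_1\wedge\dots\wedge\xi_k|\geq2\theta\prod_j|\xi_j|$. For a discrete subset $\Xi$ of a $p$-dimensional Euclidean space, put
$$
\alpha_k(\Xi)=\sup\Big\{|\xi_1\wedge\dots\wedge\xi_k|^{-1/k}:\ \xi_j\in\Xi\smallsetminus\{0\},\ |\xi_1\wedge\dots\wedge\xi_k|\geq\theta\prod_j|\xi_j|\Big\},
$$
with $\sup\emptyset=0$. If $\Xi$ is a group, then $\alpha_k(\Xi)$ is the maximum of $\cov(\Delta)^{-1/k}$ over its subgroups $\Delta$ of rank $k$, where $\cov$ denotes the covolume.

The $\alpha_k$ are continuous under the convergence in Lemma \ref{lattice}. Indeed, the nonzero elements stay away from $0$, so tuples containing a long vector are negligible. Bounded admissible tuples subconverge to admissible tuples, and reduced bases are limits of admissible tuples.

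For constants $b>1$ and $s,r>0$, define
$$
u(x)=\sum_{k=1}^p\big(b^k\alpha_k(\Xi(x))\big)^s,\qquad \mca u(x)=\int_{|v|=1}u(\exp_xrv)\,dv,
$$
where $dv$ is the invariant probability measure on the unit sphere. The function $u$ is Borel and $u\leq C\ell^{-s}$. Moreover $u\geq\ell^{-s}$ wherever $\ell<\frac12$. The next argument adapts \cite[Section 5]{EMM}.

\begin{lemma}\label{drift}
The constants $b,s,r$ can be chosen so that $\mca u\leq(1-c)u+C$ on $M$, for some $c\in(0,1)$ and $C$.
\end{lemma}

\begin{proof}
Consider first a limit as in Lemma \ref{lattice}, and let $u_\infty(z)$ be the function defined in the same way by $\Lambda(z)$. For a subgroup $\Sigma\subset\Lambda$ of rank $k\geq1$, put $\varphi_\Sigma(z)=b^k\cov(\Sigma(z))^{-1/k}$. Then $\varphi_\Sigma=b^ke^{-f}$ with $f$ as in Lemma \ref{bochner}. For small $s$ we get
$$
\Delta\varphi_\Sigma^s=\varphi_\Sigma^s\big(s^2|\nabla f|^2-s\Delta f\big)\leq-\tfrac14s\lambda\,\varphi_\Sigma^s.
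$$
By Taylor's formula and the bounds on $\nabla^jf$, there are $r\leq\frac14$ and $c>0$, independent of $b$ and $\Sigma$, such that
\begin{equation}\label{one}
\mca\varphi_\Sigma^s(0)\leq(1-3c)\varphi_\Sigma^s(0),\qquad \varphi_\Sigma(z)\leq2\varphi_\Sigma(0)\quad(|z|\leq r).
\end{equation}

Choose $\delta\in(0,1)$ with $p(2\delta)^s\leq c$, and set $b=2\delta^{-p}$. Let $a=\max_\Sigma\varphi_\Sigma(0)$. We claim that in each rank $k$ at most one primitive subgroup has $\varphi_\Sigma(0)\geq\delta a$. If $\Sigma$ and $\Sigma'$ were two of them, their intersection and their sum would have ranks $k-j$ and $k+j$ with $j\geq1$. At $z=0$ this gives
$$
b^{2k^2+2j^2}a^{-2k}\leq\cov(\Sigma\cap\Sigma')\cov(\Sigma+\Sigma')\leq\cov(\Sigma)\cov(\Sigma')\leq b^{2k^2}(\delta a)^{-2k},
$$
where the zero group has covolume $1$. This contradicts the choice of $b$.

So for $|z|\leq r$, the $k$-th term of $u_\infty(z)$ is at most $\varphi_\Sigma^s(z)+(2\delta a)^s$. Here $\Sigma$ is the subgroup of the claim, and its term is omitted if there is none. Since $a^s\leq u_\infty(0)$, \eqref{one} yields
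$$
\mca u_\infty(0)\leq(1-2c)u_\infty(0).
$$

It follows that there is a constant $\ell_0>0$ such that $\mca u(x)\leq(1-c)u(x)$ whenever $\ell(x)\leq\ell_0$. Otherwise, apply Lemma \ref{lattice} to a sequence of counterexamples. The functions $\ell_i^s\,u\circ\exp_{x_i}$ converge pointwise and boundedly to $u_\infty$, and $u_\infty(0)>0$, which contradicts the last inequality. Finally, if $\ell(x)\geq\ell_0$, then $\mca u(x)$ is bounded by \eqref{jet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
The geodesic flow preserves the Liouville measure, so $\mca$ preserves integrals. By Lemma \ref{drift}, for all $T>0$ and $j\geq1$,
$$
\int_M\min(u,T)=\int_M\mca^j\min(u,T)\leq\int_M\min\big((1-c)^ju+C/c,\,T\big).
$$
Letting $j\to\infty$ and then $T\to\infty$, we obtain $\int_Mu\leq(C/c)\vol M$.

Suppose that $\vol B(x,1)<\eps$, with $\eps$ small. Then some point has at least $(C\eps)^{-1}$ preimages in $B_{1/4}$ under $\exp_x$. So at least that many elements of $\Gamma_x$ move $0$ by at most $\frac12$. Their $1$-jets at $0$ lie in a bounded subset of $\RR^p$. Hence two of them, $\gamma\neq\gamma'$, have jets within $C\eps^{1/p}$ of each other. The element $\gamma^{-1}\gamma'$ shows that $\ell(x)\leq C\eps^{1/p}$, and thus $u(x)\geq C^{-1}\eps^{-s/p}$. Chebyshev's inequality proves the theorem, with exponent $s/p$.
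\end{proof}

We end by showing that the dependence on $\lambda$ cannot be removed. Metrics of negative Ricci curvature on the product of a surface and a circle go back to Gao \cite{G}. The point here is to control the curvature and the volume.

\begin{proposition}\label{sharp}
Let $(N,g_0)$ be a closed orientable hyperbolic manifold of dimension $n-1\geq2$. Then $N\times S^1$ admits metrics with $\sec\geq-1$, $\Ric<0$, uniformly bounded diameter and arbitrarily small volume.
\end{proposition}

\begin{proof}
Take two linearly independent fields $S_1,S_2$ of symmetric endomorphisms on $N$ with zero trace and zero divergence. On a surface they are given by holomorphic quadratic differentials. In higher dimensions such fields form an infinite-dimensional space \cite{BEM}. For $\vartheta\in\RR/2\pi\ZZ$ put $S_\vartheta=\cos\vartheta\,S_1+\sin\vartheta\,S_2$. Let $\rho_\vartheta>0$ be the mean of $|S_\vartheta|^2$, and let $f_\vartheta$ be the solution of mean zero of $\Delta f_\vartheta=\rho_\vartheta-|S_\vartheta|^2$.

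Fix $l>0$ and consider, for small $a>0$,
$$
g=\psi^2d\vartheta^2+g_0(e^{2alS_\vartheta}\cdot,\cdot),\qquad \psi=l(1+a^2f_\vartheta).
$$
Let $\nu$ be the unit normal of the slices $N\times\{\vartheta\}$. Their volume form does not depend on $\vartheta$. So their shape operator $K=aS_\vartheta+O(a^2)$ is traceless. With operators taken on the slices,
\begin{align*}
\Ric(\nu,\nu)&=-|K|^2-\psi^{-1}\Delta\psi=-a^2\rho_\vartheta+O(a^3),\\
\Ric(\nu,\cdot)|_{TN}&=\operatorname{div}K=O(a^2),\\
\Ric|_{TN}&=-(n-2)g_0+O(a).
\end{align*}
Hence $\Ric<0$ when $a$ is small enough in terms of $l$. As $a\to0$, the metric converges smoothly to $l^2d\vartheta^2+g_0$. So for small $a$ the metric $2g$ has $\sec\geq-1$, and it remains to take $l$ small.
\end{proof}

\end{document}
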